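\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem*{theo*}{Theorem}
\theoremstyle{definition}
\newtheorem{para}[prop]{}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\numberwithin{equation}{prop}

\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\V}{\mathcal V}
\newcommand{\X}{\mathfrak X}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Mb}{\overline M}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Sym}{\mathrm{Sym}}
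\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\RHom}{\mathbb R\mathrm{Hom}}
\newcommand{\RG}{\mathbb R\Gamma}
\newcommand{\Lo}{\otimes^{\mathbb L}}
\newcommand{\len}{\operatorname{length}}

\begin{document}
\title{Hodge filtrations on overholonomic arithmetic $\D$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k$ be a perfect field of characteristic $p>0$ and $\E$ a holonomic $F$-$\D^\dag$-module on a smooth formal scheme with projective special fibre, for instance an overholonomic $F$-module on a quasi-projective $k$-variety. The divisibility of Frobenius defines a filtration on the reduction of any lattice of $\E$. We prove that this filtration is always good. For all such coefficients we deduce Mazur's inequality between Newton and Hodge polygons, a formula for the valuation of the constant of the functional equation, and Milne's formula for special values of the $L$-function. Nothing is assumed about $p$, the ramification or the singularities.
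\end{abstract}

\tableofcontents

\section*{Introduction}

Let $X$ be a variety over a finite field of characteristic $p$. The complex absolute values of the zeros and poles of its zeta function are explained by $\ell$-adic cohomology. Their $p$-adic absolute values call for a $p$-adic theory. When $X$ is smooth and projective, crystalline cohomology gives three results.
\begin{enumerate}
\item There is an integral structure, and the divisibility of Frobenius on it reflects the Hodge filtration (\cite{Ma}, \cite[\S 8]{BO}).
\item The Newton polygon lies above the Hodge polygon (\emph{loc.\ cit.}).
\item The valuations of the special values of the zeta function are given by syntomic cohomology and Hodge numbers (\cite{Mi}).
\end{enumerate}

Using Berthelot's arithmetic $\D$-modules, Caro constructed in \cite{Ca} a category of $p$-adic coefficients, the overholonomic complexes. It is stable under direct images, inverse images and duality, and its $L$-functions have a cohomological expression. By \cite{CT} it contains the overconvergent $F$-isocrystals. However, $p$ is inverted in this theory and its objects come with no Hodge filtration. The purpose of this article is to extend the three results above to all overholonomic $F$-modules on quasi-projective varieties.

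More precisely, let $\X$ be a smooth formal scheme of relative dimension $d$ over the Witt vectors of a perfect field, with special fibre $X$. We allow ramified coefficients, with uniformizer $\pi$ and ramification index $e$. To lighten the notation, suppose in this introduction that $p$ is odd. The article also treats $p=2$. By a theorem of Berthelot, a coherent $F$-$\D^\dag_{\X,\Q}$-module $\E$ has a canonical model $\E_0$ over $\widehat\D^{(0)}_{\X,\Q}$, with a map $\iota:\E_0\to F^*\E_0$. Choose any coherent $\widehat\D^{(0)}_\X$-lattice $M\subset\E_0$ and put $\Mb=M/\pi M$. Mazur's recipe
\[
F^*\Fil_i\Mb=\text{image of }\ \pi^{-i}\iota(M)\cap F^*M\ \text{ in }\ F^*\Mb
\]
defines an increasing filtration of $\Mb$, whose index is raised by $e$ under vector fields. Let $h^n_i$ be the dimension of the $n$-th hypercohomology group of the complex of coherent $\cO_X$-modules
\[
\gr_i\DR(\Mb)=\bigl[\gr_{i-de}\Mb\to\Omega^1_X\otimes\gr_{i-(d-1)e}\Mb\to\cdots\to\Omega^d_X\otimes\gr_i\Mb\bigr],
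\]
placed in degrees $-d,\dots,0$. Put $\chi_i=\sum_n(-1)^nh^n_i$, and let $f$ be the structural morphism of $\X$.

\begin{theo*}[\ref{good}, \ref{mazur}, \ref{eps}, \ref{milne}]
Suppose that $X$ is projective and $\E$ is holonomic. For every lattice $M$:
\begin{enumerate}
\item $\Fil$ is a good filtration of $\Mb$.
\item The Newton polygon of $H^n(f_+\E)$ lies above the polygon in which the slope $i/e$ has multiplicity $h^n_i$.
\item Over a field with $p^a$ elements, the constant of the functional equation of $L(\E,T)$ has $\pi$-adic valuation $-a\sum_i i\chi_i$. The special values of $L(\E,T)$ are given by Milne's formula, under the usual semisimplicity hypothesis at zeros and poles of the cohomological factors.
\end{enumerate}
\end{theo*}

For $F$-crystals, including logarithmic ones, the filtration and the inequality are due to Ogus \cite{Og}. Bounds in the presence of wild ramification were found by Adolphson and Sperber for exponential sums on tori \cite{AS}, and by Kramer-Miller for characters on curves \cite{KM}. Special values with coefficients were studied for unit-root $F$-crystals in \cite{Et}, for abelian varieties in \cite{KT}, and for complexes over the Raynaud ring in \cite{MR}.

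The closest earlier work is that of Dodd \cite{Do}. He extended the gauges of Ekedahl and of Fontaine--Jannsen (\cite{Ek}, \cite{FJ}) to $\D$-modules, and proved a version of Mazur's theorem for coherent gauges. He constructed such gauges for the constant coefficient, for its extensions across a normal crossings divisor, and for reductions at almost all primes of complex Hodge modules of geometric origin. Our algebra $\cR$ is a variant of his, and the method of Section~\ref{s-coh} is his and Mazur's. The new point is that \emph{every} lattice of \emph{every} holonomic $F$-module is a coherent gauge. Our proof uses neither alterations nor semistable reduction. We do not obtain all six operations with integral coefficients; see Section~\ref{s-rem}.

The article is organized as follows.

The first section collects the results of Berthelot and Virrion that we use. In the second we describe the graded algebra $\cR$ which joins two consecutive levels of differential operators. In the third we attach to a lattice a graded $\cR$-module $\cM$, and we approximate it by a finitely generated submodule $\cN$.

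The fourth section gives a finiteness criterion: $\cM$ is finitely generated as soon as a certain torsion module attached to $\cN$ has dimension at most $d$.

In the fifth we check this condition by comparing two rates of growth. Inverse image by Frobenius multiplies the size of a sheaf by $p^d$. The $p$-curvature operators have order $p$, so using them in place of vector fields multiplies the size of a $\D$-module of dimension $\delta$ by at most $p^\delta$. For $\delta=d$ the two factors agree, and this leaves no room for large torsion.

The sixth section deals with cohomology and Newton polygons, and the seventh with $L$-functions. The last one discusses the scope of the results.

\section*{Notations}

Throughout, $k$ is a perfect field of characteristic $p>0$, $W$ is its ring of Witt vectors, and $F$ is the absolute Frobenius. We fix a totally ramified extension $E$ of $\Q_p$ of degree $e$, with ring of integers $\Lambda$ and uniformizer $\pi$. We put $\V=W\otimes_{\Z_p}\Lambda$ and $K=\V[1/p]$. The valuation $v$ satisfies $v(\pi)=1$. The Frobenius $\sigma$ of $W$ is extended $\Lambda$-linearly to $\V$.

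The letter $\X$ denotes a smooth, separated, quasi-compact formal $W$-scheme of pure relative dimension $d$. Its special fibre is $X$, with tangent sheaf $\cT$. Sheaves of functions, forms and differential operators on $\X$ are tensored with $\Lambda$ without change of notation. A \emph{chart} is an affine open subset with local coordinates. Finally,
\[
m=0\ \text{ if } p>2,\qquad m=1\ \text{ if } p=2,\qquad \rho=p^{m+1},\qquad \varphi=F^{m+1}:X\to X .
\]

\section{Reminders on arithmetic $\D$-modules}

\begin{para}[Two levels]\label{levels}
Put $\D=\widehat\D^{(m)}_\X$ and $\D'=\widehat\D^{(m+1)}_\X$. Let $\D_X$ be the sheaf of operators of level $0$ on $X$. On a chart, the sections of $\D$ are the series $\sum a_\nu\partial^{\langle\nu\rangle}$ with $a_\nu\to0$, where $\partial^{\langle\nu\rangle}=\prod_j\lfloor\nu_j/p^m\rfloor!\,\partial_j^{[\nu_j]}$. Put
\[
w(\nu)=\sum_j\lfloor\nu_j/\rho\rfloor .
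\]
Since $v_p(n!)-v_p(\lfloor n/p\rfloor!)=\lfloor n/p\rfloor$, the operators $p^{-w(\nu)}\partial^{\langle\nu\rangle}$ form a basis of $\D'$ in the same sense.

On a chart the rings of sections of $\D$ and $\D'$ are noetherian of finite global dimension, and coherent modules satisfy Theorems A and B. Change of level is flat after tensoring with $\Q$. Every coherent $\D_\Q$-module contains a \emph{lattice}, that is, a coherent $\D$-submodule which spans it over $\Q$. See \cite[3.3--3.5]{Be1} and \cite[4.4]{Be2}.
\end{para}

\begin{para}[Frobenius descent]\label{descent}
The inverse images by local liftings of Frobenius glue to an equivalence $F^*$ from coherent $\D$-modules to coherent $\D'$-modules, and likewise at higher levels. It is a Morita equivalence. Its counterpart $F^\flat$ for right modules takes $\omega_\X$ to $\omega_\X$ (\cite[2.3--2.5, 4.1]{Be2}).

Modulo $\pi$, for every $s\ge0$, the functor $F^{s*}$ is an equivalence from $\D_X$-modules to $\widehat\D^{(s)}_\X/\pi$-modules. On a chart, $\cO_X$ is free over $\cO_X^{p^s}\simeq\cO_X$, with basis the monomials whose exponents are less than $p^s$. This identifies $\widehat\D^{(s)}_\X/\pi$ with the algebra of matrices of size $p^{sd}$ over $\D_X$. The matrices with entries of order $0$ are the combinations of the $\partial^{[\nu]}$ with all $\nu_j<p^s$, and the scalar matrix $\partial_j$ is $\partial_j^{[p^s]}$.

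The $p$-curvatures $\xi^p-\xi^{[p]}$ of vector fields are central in $\D_X$ and have order $p$. Taking $s=m$, they define an $\cO_X$-linear map with central image
\[
\psi:\cT\to\varphi_*(\D/\pi).
\]
On a chart, $\theta_j:=\psi(\partial_j)$ is a unit times $\partial_j^{\langle\rho\rangle}$. If $\nu=\nu'+\rho\nu''$ with $0\le\nu'_j<\rho$, then $\partial^{\langle\nu\rangle}$ is a unit times $\partial^{\langle\nu'\rangle}\theta^{\nu''}$ in $\D/\pi$.
\end{para}

\begin{para}[Frobenius structures and holonomicity]\label{model}
A coherent $F$-$\D^\dag_{\X,\Q}$-module is a coherent module $\E$ with an isomorphism $\E\simeq F^*\E$. By \cite[4.5.4]{Be2}, extension of scalars identifies these objects with the coherent $\D_\Q$-modules $\E_0$ endowed with a $\D_\Q$-linear map $\iota:\E_0\to F^*\E_0$ which induces an isomorphism
\begin{equation}\label{Phi}
\D'_\Q\otimes_{\D_\Q}\E_0\xrightarrow{\ \sim\ }F^*\E_0 .
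\end{equation}
Iteration gives $\widehat\D^{(m+s)}_{\X,\Q}\otimes\E_0\simeq F^{s*}\E_0$ for all $s$.

By a \emph{lattice of $\E$} we mean a lattice $M\subset\E_0$. No compatibility with $\iota$ is required. We write $\Mb$ for the coherent $\D_X$-module defined by $M/\pi M=F^{m*}\Mb$. Thus $F^*M/\pi F^*M=\varphi^*\Mb$. By definition, $\E$ is \emph{holonomic} if the characteristic variety of $\Mb$ has dimension at most $d$ (\cite[5.2, 5.3]{Be3}). Virrion proved that then $\mathcal Ext^j(\E,\D^\dag_{\X,\Q})=0$ for $j\ne d$ (\cite[III.4.2]{Vi}).
\end{para}

\begin{lemm}\label{ext}
If $\E$ is holonomic, then $\mathcal Ext^j_{\D_\Q}(\E_0,\D_\Q)=0$ for $j>d$.
\end{lemm}

\begin{proof}
Let $\mathcal F$ be this coherent right module. By flatness and Virrion's theorem, it becomes zero over $\D^\dag_{\X,\Q}$, hence over $\widehat\D^{(m+s)}_{\X,\Q}$ for some $s$. By flatness and Morita equivalence, its extension to that level is $\mathcal Ext^j(F^{s*}\E_0,\widehat\D^{(m+s)}_{\X,\Q})\simeq F^{s\flat}\mathcal F$. Therefore $\mathcal F=0$.
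\end{proof}

\begin{para}[Direct image]\label{direct}
Suppose that $f:\X\to\operatorname{Spf}W$ is proper, and let $M$ be a lattice of $\E$. The complex of $\V$-modules $f_+M=\RG(\X,\omega_\X\Lo_\D M)$ is perfect, $(f_+M)_\Q=f_+\E$, and Frobenius descent gives
\begin{equation}\label{frobdirect}
\RG(\X,\omega_\X\Lo_{\D'}F^*M)\simeq\sigma^*f_+M
\end{equation}
(\cite[3.4.4]{Be2}, \cite[3.5, 4.3]{Be3}). Through this isomorphism, $\iota$ induces the Frobenius structure $f_+\E\simeq\sigma^*f_+\E$. We regard it as a $\sigma^{-1}$-linear bijection $\Psi$ of each $H^n(f_+\E)$. The \emph{slopes} of $H^n(f_+\E)$ are those of $\Psi$, normalized so that $p$ has slope $1$.
\end{para}

\section{The algebra joining two levels}

\begin{defi}
For $i\in\Z$ put $I_i=\D\cap\pi^i\D'$, the intersection being taken in $\D'_\Q$. These are two-sided ideals of $\D$, with $I_iI_j\subset I_{i+j}$ and $I_i=\D$ for $i\le0$. We set
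\[
\cR=\bigoplus_{i\in\Z}I_it^{-i}\subset\D[t,t^{-1}],\qquad u=\pi t^{-1},\qquad A=\V[t,u]/(tu-\pi).
\]
Then $\cR$ is a graded $A$-algebra, with $\deg t=-1$ and $\deg u=1$. We write $\cS$ for $\Sym(\cT)$, graded by placing $\cT$ in degree $e$.
\end{defi}

For $m=0$ and $e=1$, $\cR$ is Dodd's algebra $\widehat\D^{(0,1)}_\X$, and the next lemma corresponds to \cite[Theorem 1.3]{Do}.

\begin{lemm}\label{rees}
\begin{enumerate}
\item The functor $\varphi^*$ identifies graded modules over $\bigoplus_i\D_{X,\le\lfloor i/e\rfloor}$, formed with the filtration by order, with graded $\cR/t$-modules. It identifies graded $\cS$-modules with graded $\cR/(t,u)$-modules. The central sequence $(t,u)$ is regular.
\item Let $J\subset\D/\pi$ be the ideal generated by the image of $\psi$, and put $J^n=\D/\pi$ for $n\le0$. Then $\cR/u=\bigoplus_iJ^{\lceil i/e\rceil}t^{-i}$. On a chart, this is a finite module over the central subalgebra generated by $\cO_X^\rho$, $t$ and the $\theta_jt^{-e}$.
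\item If $U$ is a chart, every graded left or right ideal of $\cR(U)$ is finitely generated.
\end{enumerate}
\end{lemm}

\begin{proof}
By \ref{levels}, on a chart $I_i$ consists of the series $\sum a_\nu\partial^{\langle\nu\rangle}\in\D$ such that $v(a_\nu)+e\,w(\nu)\ge i$ for all $\nu$.

Division by $\pi^i$ embeds $(\cR/t)_i=I_i/I_{i+1}$ in $\D'/\pi$, and turns multiplication by $u$ into inclusion. The image is spanned by the basis elements with $e\,w(\nu)\le i$. By \ref{descent} with $s=m+1$, it consists of the matrices whose entries have order at most $\lfloor i/e\rfloor$. This proves (1).

Since $I_i\cap\pi\D=\pi I_{i-1}$, the sheaf $(\cR/u)_i$ is the image of $I_i$ in $\D/\pi$. It is spanned by the $\partial^{\langle\nu\rangle}$ with $e\,w(\nu)\ge i$. This proves (2).

Put $R=\cR(U)$. The rings $R/t$ and $R/u$ are noetherian by (1) and (2). Hence so are $R/\pi=R/tu$ and the graded ring of $R$ for the $\pi$-adic filtration. Given a graded ideal of $R$, choose finitely many homogeneous elements of it whose $\pi$-adic initial forms generate its initial ideal. They generate the ideal, since each homogeneous component of $R$ is $\pi$-adically separated and complete.
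\end{proof}

\begin{para}\label{B}
We have $\cR[1/t]=\D[t^{\pm1}]$ and $\cR[1/u]=\mathcal B[u^{\pm1}]$, where $\mathcal B=\bigcup_i\pi^{-i}I_i=\D_\Q\cap\D'$. The bases of \ref{levels} show that $\mathcal B/\pi^n=\D'/\pi^n$ for every $n$.
\end{para}

\section{The Hodge filtration of a lattice}

Let $\E$ be a coherent $F$-$\D^\dag_{\X,\Q}$-module and $M$ a lattice of $\E$.

\begin{defi}\label{deffil}
We put
\[
M^i=M\cap\iota^{-1}(\pi^iF^*M),\qquad \cM=\bigoplus_iM^it^{-i},\qquad M_\infty=\bigcup_i\pi^{-i}M^i=\iota^{-1}(F^*M).
\]
Since $I_jM^i\subset M^{i+j}$, $\cM$ is a graded $\cR$-module. The map $\pi^{-i}\iota$ embeds $(\cM/t)_i=M^i/M^{i+1}$ in $\varphi^*\Mb$. By \ref{rees}(1), the image is $\varphi^*\Fil_i\Mb$ for a unique $\cO_X$-submodule $\Fil_i\Mb\subset\Mb$, and
\[
\Fil_i\Mb\subset\Fil_{i+1}\Mb,\qquad \cT\cdot\Fil_i\Mb\subset\Fil_{i+e}\Mb .
\]
We call $\Fil$ the \emph{Hodge filtration}.

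An exhaustive filtration $G$ of $\Mb$ with these two properties is \emph{good} if $\bigoplus_iG_i$ is coherent over $\bigoplus_i\D_{X,\le\lfloor i/e\rfloor}$. It amounts to the same to ask that, for each $b\in\Z$, the filtration $n\mapsto G_{b+en}$ be good in the usual sense.
\end{defi}

\begin{para}\label{first}
As $M$ is coherent and $\X$ is quasi-compact, there is an integer $j_0$ with $M^{j_0}=M$. Then $M^i\supset I_{i-j_0}M$. The sheaf $M/I_{i-j_0}M$ is $\cO_\X$-coherent and killed by a power of $\pi$. For $i\ge j_0$, the image of $M^i$ in it is the kernel of a map to the quasi-coherent sheaf $\pi^{j_0}F^*M/\pi^iF^*M$. Hence $M/M^i$ is $\cO_\X$-coherent and $M^i$ is $\D$-coherent. In particular $\Fil_i\Mb$ is $\cO_X$-coherent, and zero for $i<j_0$.

On a chart, $\D_\Q$ is dense in $\D'_\Q$, so $\iota(\E_0)$ is dense in $F^*\E_0$ by \eqref{Phi}. Therefore
\begin{equation}\label{Minfty}
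M_\infty/\pi M_\infty\xrightarrow{\ \sim\ }F^*M/\pi F^*M ,
\end{equation}
and the Hodge filtration is exhaustive.
\end{para}

\begin{para}[A finitely generated approximation]\label{approx}
Fix $c\ge j_0$ such that $\Fil_c\Mb$ generates $\Mb$ over $\D_X$. Put
\[
N^i=\sum_{j_0\le j\le c}I_{i-j}M^j,\qquad \cN=\bigoplus_iN^it^{-i}\subset\cM,\qquad N_\infty=\bigcup_i\pi^{-i}N^i .
\]
The $\cR$-module $\cN$ is finitely generated on each chart. The $N^i$ are $\D$-coherent and the $M/N^i$ are $\cO_\X$-coherent. For $i\le j_0$ we have $N^i=M$.
\end{para}

\begin{lemm}\label{ends}
We have $N_\infty=M_\infty$.
\end{lemm}

\begin{proof}
We work with sections on a chart. The module $N_\infty$ is finitely generated over $\mathcal B$, has no $\pi$-torsion, and spans $\E_0$. By \ref{B}, its $\pi$-adic completion $\widehat N_\infty$ is a torsion-free $\D'$-module with the same generators. In the sequence
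\[
\D'_\Q\otimes_{\D_\Q}\E_0\longrightarrow\widehat N_\infty[1/\pi]\longrightarrow F^*\E_0
\]
the first map is therefore surjective, and the composite is the isomorphism \eqref{Phi}. Hence $\widehat N_\infty\to F^*M$ is injective. It is surjective modulo $\pi$ by the choice of $c$, so it is bijective. With \eqref{Minfty}, this gives $N_\infty/\pi\simeq M_\infty/\pi$. Thus $\pi$ acts injectively on the torsion module $M_\infty/N_\infty$, which must be zero.
\end{proof}

\begin{para}[Two torsion modules]\label{torsion}
Let $T\subset\cN/t$ be the submodule of sections killed by a power of $u$. Let $T'\subset\cN/u$ be the submodule of sections killed by a power of $t$. By \ref{rees}(3), both are finitely generated on each chart.

By \ref{ends}, $T_i$ is the kernel of $N^i/N^{i+1}\to\varphi^*\Mb$. The image of this map is $\varphi^*G_i$, where $G$ is a good filtration of $\Mb$.

Similarly, $T'_i$ is the kernel of $N^i/\pi N^{i-1}\to M/\pi M$. We denote the image by $C^i$. The $C^i$ form a decreasing filtration of $M/\pi M$.
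\end{para}

\section{A finiteness criterion}

\begin{defi}
Let $Q$ be a finitely generated graded $\cR$-module killed by powers of $t$ and $u$. By \ref{rees}(1), it has a finite filtration with quotients $\varphi^*H$, where the $H$ are coherent graded $\cS$-modules. We say that $Q$ is \emph{small} if the supports of these $H$ in the cotangent bundle $T^*X$ have dimension at most $d$. This does not depend on the filtration, and it passes to submodules, quotients and extensions.
\end{defi}

The argument that follows is a form of Gabber's construction of maximal pure extensions by biduality (see \cite[Appendix IV]{Bj}).

\begin{prop}\label{criterion}
Suppose that $\E$ is holonomic and that the module $T$ of \ref{torsion} is small. Then $\cM$ is finitely generated over $\cR$ on each chart.
\end{prop}

\begin{proof}
Let $U$ be a chart, $R=\cR(U)$, $N=\cN(U)$ and $Q=\cM(U)/N$. All modules below are graded. Each element of $Q$ is killed by a power of $t$, because $N^i=M^i$ for $i\le j_0$. It is also killed by a power of $u$, by \ref{ends}.

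The kernel of $t$ on $Q$ is, up to a shift, the kernel of $N/t\to\cM(U)/t$. This is $T(U)$. Multiplication by $t^j$ embeds $\ker t^{j+1}/\ker t^j$ in $\ker t$. Hence every finitely generated submodule $Q'\subset Q$ is small.

We claim that
\begin{equation}\label{grade}
\Ext^j_R(Q',R)=0\qquad\text{for } j\le d+1 .
\end{equation}
By d\'evissage it suffices to treat a small module over $\overline R=R/(t,u)$. Since $(t,u)$ is a central regular sequence, for such a module $\Ext^j_R(-,R)=\Ext^{j-2}_{\overline R}(-,\overline R)$. Now $\overline R$ is a matrix algebra over the regular ring $\cS(U)$ of dimension $2d$, and the support has codimension at least $d$. The claim follows.

For a finitely generated $R$-module $N'$, put $P(N')=\tau_{\le d}\RHom_R(N',R)$. Evaluation gives a natural map
\[
N'\longrightarrow H^0\RHom_{R^{\mathrm{op}}}(P(N'),R)=:N'^{\,\sharp} ,
\]
whose target is finitely generated by \ref{rees}(3). We have $N[1/\pi]=\E_0(U)[t^{\pm1}]$, a perfect module over $R[1/\pi]=\D_\Q(U)[t^{\pm1}]$. By \ref{ext}, the truncation has no effect once $\pi$ is inverted. So biduality gives $N^\sharp[1/\pi]=N[1/\pi]$.

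Now let $N\subset N'\subset\cM(U)$ with $N'$ finitely generated. By \eqref{grade}, applied to $N'/N$, the map $P(N')\to P(N)$ is an isomorphism. Hence $N^\sharp=N'^{\,\sharp}$. By naturality, the inclusion $N'\subset N[1/\pi]$ factors through $N^\sharp$. Thus $\cM(U)$ is contained in the image of $N^\sharp$ in $N[1/\pi]$. That image is finitely generated, and we conclude by \ref{rees}(3).
\end{proof}

\section{The Hodge filtration is good}

From now on $X$ is projective. We fix an ample invertible sheaf $L$ on $X$ such that $\cT\otimes L$ is ample. We do not assume that $L$ lifts to $\X$.

\begin{lemm}\label{serre}
Let $H$ be a coherent graded $\Sym(\cT)$-module, with $\cT$ in degree $1$, and let $V\ne0$ be a vector bundle of constant rank on $X$. For $n\gg0$ the following hold.
\begin{enumerate}
\item $H^q(X,H_l\otimes L^n\otimes V)=0$ for all $q>0$ and all $l\le n$.
\item If the support of $H$ in $T^*X$ has dimension at most $d$, then
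\[
\sum_{l\le n}\chi(H_l\otimes L^n\otimes V)=\operatorname{rk}(V)\,\mu\, n^d+O(n^{d-1}),
\]
where $\mu$ depends only on the $d$-dimensional cycle of $H$.
\item $\chi(H_n\otimes L^n\otimes V)\ge0$. If this number is $O(n^{d-1})$, the support of $H$ has dimension at most $d$.
\end{enumerate}
\end{lemm}

\begin{proof}
The sheaf $\cO(1)\otimes L$ is ample on $\operatorname{Proj}\Sym(\cT\oplus\cO_X)$ and on $\operatorname{Proj}\Sym(\cT)$. We apply Serre vanishing and the theory of the Hilbert polynomial. For (1) and (2), use on the first scheme the module $H[z]$, whose component of degree $n$ is $\bigoplus_{l\le n}H_l$. For (3), use $H$ on the second.
\end{proof}

We apply this lemma to graded $\cS$-modules by separating the degrees according to their class modulo $e$. We also use the fact that $F^{s*}(\mathcal F\otimes L^n)$ and $\mathcal F\otimes L^n\otimes F^s_*\cO_X$ have cohomology groups of the same dimensions. Here $F^s_*\cO_X$ has rank $p^{sd}$.

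\begin{prop}\label{small}
If $\E$ is holonomic, the modules $T$ and $T'$ of \ref{torsion} are small.
\end{prop}

\begin{proof}
\emph{Step 1 (an identity).} Put $Y_i=(M/\pi M)/C^{i+1}$. Multiplication by $\pi$ induces a map $M/N^i\to M/N^{i+1}$. Its cokernel is $Y_i$. Its kernel is isomorphic to $(\pi M\cap N^{i+1})/\pi N^i=T'_{i+1}$. The Grothendieck group of coherent $\cO_\X$-modules killed by a power of $\pi$ is that of coherent $\cO_X$-modules. In this group we get
\[
[Y_i]-[T'_{i+1}]=[M/N^{i+1}]-[M/N^i]=[N^i/N^{i+1}]=[\varphi^*G_i]+[T_i].
\]
Fix $b\in\Z$, put $i=b+en$, and let $n$ tend to infinity. Twisting by $\varphi^*L^n=L^{\rho n}$ gives
\begin{equation}\label{identity}
\chi\bigl((T_i\oplus T'_{i+1})\otimes L^{\rho n}\bigr)=\chi(Y_i\otimes L^{\rho n})-\chi\bigl(\varphi^*(G_i\otimes L^n)\bigr).
\end{equation}

\emph{Step 2 (growth of the good filtration).} The characteristic cycle of $\Mb$ does not depend on the good filtration, and it has dimension at most $d$. By \ref{serre}(1) and (2), there is thus a constant $\mu$ such that, for any fixed $b'\in\Z$ and $s\ge0$, and for $n\gg0$,
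\begin{equation}\label{growth}
h^0\bigl(F^{s*}(G_{b'+en}\otimes L^n)\bigr)=\chi\bigl(F^{s*}(G_{b'+en}\otimes L^n)\bigr)=p^{sd}\mu n^d+O(n^{d-1}).
\end{equation}
In particular, the last term of \eqref{identity} is $\rho^d\mu n^d+O(n^{d-1})$.

\emph{Step 3 (growth of $Y_i$).} Let $\cS$ act on $\varphi_*\gr_C=\bigoplus_j\varphi_*(C^j/C^{j+1})$ through $\psi$. This module is a quotient of $\varphi_*(\cN/(t,u))$, so it is coherent by \ref{rees}(2). Choose, for finitely many $j$, coherent $\cO_X$-submodules $\mathcal F_j\subset\varphi_*C^j$ whose images generate it. The action of $\psi$ gives a map
\[
\bigoplus_{j,l}\Sym^l(\cT)\otimes\mathcal F_j\longrightarrow\varphi_*(M/\pi M).
\]
Give the term of index $(j,l)$ the degree $j+el$. It maps into $\varphi_*C^{j+el}$. We thus obtain a surjection of coherent graded $\cS$-modules from the source onto $\varphi_*\gr_C$.

Apply \ref{serre}(1) to the kernel and to the target of this surjection. For $n\gg0$, after twisting by $L^n$, it is surjective on global sections in every degree $\le i$, and the target has no higher cohomology in those degrees. Now $Y_i$ has a finite filtration with quotients $C^j/C^{j+1}$, $j\le i$. So $Y_i\otimes L^{\rho n}$ has no higher cohomology, and the map
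\[
\bigoplus_{j+el\le i}H^0\bigl(X,\Sym^l(\cT)\otimes\mathcal F_j\otimes L^n\bigr)\longrightarrow H^0\bigl(X,\varphi_*Y_i\otimes L^n\bigr)
\]
is surjective.

In this sum, $l-n$ is bounded above independently of $n$. The $\mathcal F_j$ lie in a fixed step of the filtration $\varphi_*F^{m*}G$. As $p$-curvatures have order $p$, they send $G_s$ into $G_{s+ep}$. Hence there is $b'$, independent of $n$, such that our surjection factors through $H^0(X,\varphi_*F^{m*}G_{b'+epn}\otimes L^n)$. Using \eqref{growth} with $pn$ in place of $n$, we find
\[
\chi(Y_i\otimes L^{\rho n})\le h^0\bigl(F^{m*}(G_{b'+epn}\otimes L^{pn})\bigr)=p^{md}\mu\,(pn)^d+O(n^{d-1})=\rho^d\mu n^d+O(n^{d-1}).
\]

\emph{Step 4 (conclusion).} By Steps 2 and 3, the left side of \eqref{identity} is bounded above by a multiple of $n^{d-1}$. Filter $T$ and $T'$ with quotients $\varphi^*H$. That left side becomes a finite sum of terms $\chi(H_{i'}\otimes L^n\otimes\varphi_*\cO_X)$, with $i'=i$ or $i'=i+1$. By \ref{serre}(3) these terms are eventually nonnegative, so each is $O(n^{d-1})$. This holds for every $b$. By \ref{serre}(3) again, every $H$ has support of dimension at most $d$.
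\end{proof}

\begin{theo}\label{good}
Let $X$ be projective, $\E$ a holonomic $F$-$\D^\dag_{\X,\Q}$-module and $M$ any lattice of $\E$. Then $\cM$ is finitely generated over $\cR$ on each chart, and the Hodge filtration of $\Mb$ is good.
\end{theo}

\begin{proof}
The first assertion follows from \ref{criterion} and \ref{small}. Take a finite covering by charts. By Theorem A, $\cM=\cN$ once the integer $c$ of \ref{approx} is large enough. Then $\Fil=G$.
\end{proof}

\begin{rema}
The support of $\gr^\Fil\Mb$ is therefore Berthelot's characteristic variety of $\E$. When $p$ is odd and $e=1$, Theorem \ref{good} and \eqref{Minfty} say that $\cM$ is a coherent $F^{-1}$-gauge in the sense of \cite{Do}.
\end{rema}

\section{Newton and Hodge polygons}\label{s-coh}

We keep the hypotheses of \ref{good}.

\begin{defi}
Let $\Fil_i\DR(\Mb)$ be the subcomplex of the de Rham complex of $\Mb$ whose term in degree $j-d$ is $\Omega^j_X\otimes\Fil_{i-(d-j)e}\Mb$. The \emph{Hodge numbers} of $M$ are
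\[
h^n_i=\dim_kH^n\bigl(X,\gr_i\DR(\Mb)\bigr).
\]
We put $\chi_i=\sum_n(-1)^nh^n_i$.
\end{defi}

The complex $\gr\,\DR(\Mb)$ is the Koszul complex of the coherent $\cS$-module $\gr^\Fil\Mb$, twisted by $\omega_X$. So $\gr_i\DR(\Mb)$ is acyclic for $|i|\gg0$, and only finitely many $h^n_i$ are nonzero.

For a complex $P$ of graded free $A$-modules, let $P_i$ be its component of degree $i$. Put $P_{-\infty}=P/(t-1)$ and $P_\infty=P/(u-1)$. These are the inductive limits of the $P_i$ along $t$ and along $u$.

\begin{prop}\label{gauge}
There is a bounded complex $P$ of graded free $A$-modules with the following properties.
\begin{enumerate}
\item $P^n$ has a homogeneous basis with exactly $h^n_i$ elements of degree $i$.
\item There are quasi-isomorphisms $P_{-\infty}\simeq f_+M$ and $P_\infty\simeq\sigma^*f_+M$.
\item The Frobenius structure of $f_+\E$ is induced by the map $P_{-\infty}[1/\pi]\to P_\infty[1/\pi]$ which multiplies each basis element of degree $i$ by $\pi^i$.
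\end{enumerate}
\end{prop}

\begin{proof}
Since $\omega_\X$ is a right $\D'$-module, $\omega_A=\omega_\X\otimes_\V A$ is a graded right $\cR$-module. Put
\[
\Gamma=\RG(\X,\omega_A\Lo_\cR\cM).
\]
The space $\X$ is noetherian of finite dimension, so this construction commutes with localization. Inverting $t$, we see that the limit of the $\Gamma_i$ along $t$ is $f_+M$.

Inverting $u$, we see that their limit along $u$ is $\RG(\X,\omega_\X\Lo_{\mathcal B}M_\infty)$. It maps by $\iota$ to the complex \eqref{frobdirect}. This map is an isomorphism modulo $\pi$, by \ref{B} and \eqref{Minfty}. It is an isomorphism after inverting $\pi$, by \eqref{Phi} and flatness. It is thus an isomorphism. The resulting map $\Gamma_i\to\sigma^*f_+M$ is induced by $\pi^{-i}\iota$.

The sheaves $\omega_A$, $\cR$ and $\cM$ have neither $t$-torsion nor $u$-torsion. By \ref{rees}(1) and the filtered Spencer resolution of $\omega_X$, we obtain, up to a twist by a power of $\sigma$,
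\[
(\Gamma\Lo_AA/t)_i\simeq\RG\bigl(X,\Fil_i\DR(\Mb)\bigr),\qquad
(\Gamma\Lo_AA/(t,u))_i\simeq\RG\bigl(X,\gr_i\DR(\Mb)\bigr).
\]
The first complex is the cone of $t:\Gamma_{i+1}\to\Gamma_i$. Its cohomology is finite-dimensional over $k$, and it vanishes for $i<j_0$. Hence $\Gamma_i\simeq f_+M$ for $i\le j_0$, and every $\Gamma_i$ is perfect over $\V$.

Next consider $\Delta=\Gamma\Lo_AA/u$. By the second formula, $t:\Delta_{i+1}\to\Delta_i$ is an isomorphism for all $i$ beyond some $i_1$. On each chart of a finite covering, resolve $\cM/u$ by graded free $\cR/u$-modules of finite rank. This is possible by \ref{good}. Since $\omega_A/u$ is concentrated in degrees $\le0$, each sheaf $\mathcal Tor_j^{\cR/u}(\omega_A/u,\cM/u)$ vanishes in large degrees. So for each fixed $n$ we have $H^n(\Delta_i)=0$ when $i\gg0$. It follows that $\Delta_i=0$ for all $i>i_1$. In other words, $u:\Gamma_{i-1}\to\Gamma_i$ is then an isomorphism.

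The total cohomology of $\Gamma$ is therefore finitely generated over $A$. The ring $A$ is regular, and $(t,u)$ is its only maximal graded ideal. We take for $P$ a minimal graded free resolution of $\Gamma$. Its differentials vanish modulo $(t,u)$, which gives (1). Property (2) was proved above. Finally, the Frobenius structure is $\pi^i$ times the composite $P_{-\infty}[1/\pi]\simeq P_i[1/\pi]\simeq P_\infty[1/\pi]$. This map does not depend on $i$, and it is the one described in (3).
\end{proof}

\begin{theo}\label{mazur}
Let $X$ be projective, $\E$ holonomic and $M$ any lattice of $\E$. Let $s_n$ be the sum of the slopes of $H^n(f_+\E)$.
\begin{enumerate}
\item For each $n$, the Newton polygon of $H^n(f_+\E)$ lies above the \emph{Hodge polygon}, in which the slope $i/e$ has multiplicity $h^n_i$.
\item We have $\sum_n(-1)^n\dim_KH^n(f_+\E)=\sum_i\chi_i$ and $e\sum_n(-1)^ns_n=\sum_ii\chi_i$.
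\item Suppose that $\sum_{n,i}h^n_i=\sum_n\dim_KH^n(f_+\E)$. Then each $H^n(f_+M)$ is torsion-free, and the elementary divisors of $\Psi$ on it are the $\pi^i$, with multiplicities $h^n_i$. In particular the two polygons of (1) have the same endpoints.
\end{enumerate}
\end{theo}

\begin{proof}
Write $x_+=\max(x,0)$. Let $H$ be the image of $H^n(f_+M)$ in $H^n(f_+\E)$, and let $\pi^{a_1},\pi^{a_2},\dots$ be the elementary divisors of $\Psi$ on $H$, with $a_1\le a_2\le\cdots$. The image of $H^n(P_i)$ in $H$ lies in $H^{(i)}=H\cap\Psi^{-1}(\pi^iH)$. The map $P_i\to P_{-\infty}$ is injective, and a basis element of degree $j$ contributes $\V/\pi^{(i-j)_+}$ to its cokernel. Therefore
\[
\sum_\nu(i-a_\nu)_+=\len(H/H^{(i)})\le\len H^n(P_{-\infty}/P_i)\le\sum_j(i-j)_+h^n_j .
\]
Both outer terms are linear between consecutive integers, so the inequality holds for all real $i$. By Legendre transformation, the polygon with slopes $a_\nu/e$ lies above the Hodge polygon. The Newton polygon lies above the former, because $\bigwedge^s\Psi$ is divisible by $\pi^{a_1+\dots+a_s}$ on $\bigwedge^sH$. This proves (1).

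The first equality of (2) follows by counting the ranks of the $P^n$. For the second, take determinants in \ref{gauge}(3). The quasi-isomorphisms of \ref{gauge}(2) are defined over $\V$, so they contribute units.

Under the hypothesis of (3), the differentials of $P_{-\infty}[1/\pi]$ vanish. Hence those of $P$ vanish, and the assertion follows from \ref{gauge}.
\end{proof}

\begin{rema}
For $M=\cO_\X$, the filtration has a single jump, at $i=0$, and $h^n_{e(d-j)}=\dim H^{n+d-j}(X,\Omega^j_X)$. In this case $\Psi$ is $p^d$ times the inverse of the crystalline Frobenius (\cite{Ab}), and \ref{mazur}(1) is the theorem of Mazur and Ogus.
\end{rema}

\section{Application to $L$-functions}

In this section $k$ has $p^a$ elements, $X$ is projective, $\E$ is holonomic and $M$ is any lattice of $\E$.

\begin{para}
The operator $\Psi^a$ is $K$-linear. We put
\[
L(\E,T)=\prod_n\det\nolimits_K\bigl(1-T\Psi^a\mid H^n(f_+\E)\bigr)^{(-1)^{n+1}},\qquad
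\varepsilon(\E)=\prod_n\det\nolimits_K\bigl(-\Psi^a\mid H^n(f_+\E)\bigr)^{(-1)^{n+1}} .
\]
Up to the normalization of Frobenius, the first product is the cohomological expression of the Euler product attached to the dual of $\E$ (\cite[6.5]{Ca}). The second is the constant in its functional equation. For $\E=\cO_{\X,\Q}$ one has $L(\E,T)=Z(X,T)^{(-1)^d}$.

Theorem \ref{mazur}(1) bounds the $p$-adic Newton polygon of each factor of $L(\E,T)$. Theorem \ref{mazur}(2) gives the following exact formula.
\end{para}

\begin{coro}\label{eps}
We have $v(\varepsilon(\E))=-a\sum_i i\,\chi\bigl(X,\gr_i\DR(\Mb)\bigr)$.
\end{coro}

\begin{defi}
Let $\alpha\in E^\times$ and $r=v(\alpha)$. With the notation of \ref{gauge}, let $\mathrm{can}:P_r\to P_{-\infty}$ be the natural map. Let $\Psi_\alpha$ be the product of the unit $\pi^r/\alpha$ and of the composite $P_r\to P_\infty\simeq\sigma^*P_{-\infty}$. We regard it as a $\Lambda$-linear map of complexes $P_r\to P_{-\infty}$. On rational cohomology it induces $\alpha^{-1}\Psi\circ\mathrm{can}$. The \emph{syntomic complex} of $M$ at $\alpha$ is
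\[
S_\alpha=\operatorname{Cone}(\mathrm{can}-\Psi_\alpha:P_r\to P_{-\infty})[-1].
\]
The composites
\[
\beta:H^n(S_\alpha)\to H^n(P_r)\xrightarrow{\mathrm{can}}H^n(P_{-\infty})\to H^{n+1}(S_\alpha)
\]
satisfy $\beta^2=0$. When the complex $(H^\bullet(S_\alpha),\beta)$ has finite cohomology groups, we write $\chi(S_\alpha,\beta)$ for the alternating sum of their lengths over $\Lambda$.
\end{defi}

\begin{theo}\label{milne}
Suppose that, for every $n$, $\alpha^a$ is not a multiple root of the minimal polynomial of $\Psi^a$ on $H^n(f_+\E)$. Let $L^*$ be the first nonzero coefficient of the expansion of $L(\E,(Z/\alpha)^a)$ in powers of $1-Z$. Then $\chi(S_\alpha,\beta)$ is defined, and
\[
v(L^*)=\chi(S_\alpha,\beta)+a\sum_{i<r}(r-i)\,\chi\bigl(X,\gr_i\DR(\Mb)\bigr).
\]
If $\alpha^a$ is not an eigenvalue of $\Psi^a$ on any $H^n(f_+\E)$, then $L^*=L(\E,\alpha^{-a})$, the groups $H^n(S_\alpha)$ are finite, and $\chi(S_\alpha,\beta)=\sum_n(-1)^n\len_\Lambda H^n(S_\alpha)$.
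\end{theo}

\begin{proof}
Put $z=1-Z$, and consider the complex of finite free $\Lambda[[z]]$-modules
\[
\mathcal C=\operatorname{Cone}\bigl(\mathrm{can}-Z\Psi_\alpha:P_r[[z]]\to P_{-\infty}[[z]]\bigr).
\]
In degree $n$ the determinant of this map is $\det(\mathrm{can})\det(1-Z\,\mathrm{can}^{-1}\Psi_\alpha)$, which is nonzero. Its first factor has valuation $a\sum_i(r-i)_+h^n_i$, since $\V$ has rank $a$ over $\Lambda$. The modules $H^n(\mathcal C)$ are thus torsion. Let $g_n$ be their characteristic power series. As $\Psi$ is $\sigma^{-1}$-linear, $\det_E(1-T\Psi)=\det_K(1-T^a\Psi^a)$. Hence, up to a unit of $\Lambda[[z]]$,
\begin{equation}\label{char}
\prod_ng_n^{(-1)^n}=\pi^{a\sum_i(r-i)_+\chi_i}\,L(\E,(Z/\alpha)^a)^{-1}.
\end{equation}

Let $\gamma_n:H^n(\mathcal C)[z]\to H^n(\mathcal C)/z$ be the natural map, where $[z]$ denotes the kernel of $z$. The hypothesis implies that $z$ kills the localization of $H^n(\mathcal C)$ at the prime $(z)$. By the structure theory of torsion $\Lambda[[z]]$-modules, $\gamma_n$ then has finite kernel and cokernel, and the first nonzero coefficient of $g_n$ has valuation $\len\operatorname{coker}\gamma_n-\len\ker\gamma_n$.

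On the other hand $\mathcal C/z=S_\alpha[1]$. This gives exact sequences
\[
0\to H^{n-1}(\mathcal C)/z\to H^n(S_\alpha)\to H^n(\mathcal C)[z]\to0 .
\]
Up to sign, $\beta$ is the Bockstein map for $z$, so it is induced by $\gamma_n$. The $n$-th cohomology group of $(H^\bullet(S_\alpha),\beta)$ is therefore an extension of $\ker\gamma_n$ by $\operatorname{coker}\gamma_{n-1}$. Thus the first nonzero coefficient of the left side of \eqref{char} has valuation $-\chi(S_\alpha,\beta)$, and the formula follows.

Under the last hypothesis $S_\alpha[1/\pi]$ is acyclic, and the remaining assertions are immediate.
\end{proof}

\section{On the scope of the results}\label{s-rem}

\begin{para}[Overholonomic complexes]
An overholonomic $F$-complex on a quasi-projective variety is represented by an overholonomic $F$-complex on a formal projective space (\cite[\S4]{Ca}). Its cohomology sheaves are holonomic (\cite{CT}, \cite{Ca2}). Theorem \ref{good} applies to each of them. The hypercohomology spectral sequence then bounds the Newton polygons of the complex, and its $L$-function and $\varepsilon$-factor are the alternating products of those of its cohomology sheaves.

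If $\E$ has a Frobenius structure only for a power $F^s$, the results apply to $\bigoplus_{j<s}F^{j*}\E$. Its cohomology has the same normalized slopes as that of $\E$, with multiplicities multiplied by $s$.
\end{para}

\begin{para}[What is not proved]
The Hodge filtration is canonically attached to the lattice, but it depends on the lattice, as it already does over a point. We do not construct preferred lattices in extraordinary inverse images by closed immersions, or in direct images by open immersions. So we do not obtain a formalism of six operations on coherent gauges.

The projectivity of $X$ is used in an essential way in Proposition \ref{small}. We have not shown that the Hodge filtration is good for a holonomic $F$-module given only on an affine formal scheme.
\end{para}

\end{document}
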